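\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\let\om=\omega
\let\Om=\Omega
\let\pa=\partial
\let\na=\nabla
\let\ep=\epsilon
\let\lsm=\lesssim
\let\lap=\lessapprox
\newcommand{\T}{\mathbb T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\sK}{\mathsf K}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[The $L^2$ threshold for the Kolmogorov flow]{The optimal $L^2$ threshold exponent for enhanced dissipation near the Kolmogorov flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove nonlinear enhanced dissipation near the Kolmogorov flow on a non-square torus for all vorticity perturbations of size $\nu^{1/2}|\log\nu|^{-N_0}$ in $L^2$, where $\nu$ is the viscosity and $N_0$ is an absolute constant. This enlarges the basin of size $\nu^{\frac23+}$ found by Wei, Zhang and Zhao. The exponent $\frac12$ is optimal: for some perturbations of size $\ep$, the non-shear part is amplified by a factor $ce^{c\ep^2/\nu}$.
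\end{abstract}
\maketitle

\section{Introduction}

We consider the 2-D Navier--Stokes equations on $\T^2_\delta=\T_{2\pi\delta}\times\T_{2\pi}$, $0<\delta<1$, for a vorticity of mean zero:
\begin{equation}\label{NS}
\pa_t\Om+U\cdot\na\Om=\nu\Delta\Om,\qquad U=(\pa_y,-\pa_x)(-\Delta)^{-1}\Om,\qquad \Om|_{t=0}=\Om_0 .
\end{equation}
The Kolmogorov flow, or bar state, is the solution $\Om=ae^{-\nu t}\sin y$. We write $P_0$ for the average in $x$, $P_{\neq0}=I-P_0$, and $P_2$ for the orthogonal projection onto $\mathrm{span}\{\sin y,\cos y\}$.

Beck and Wayne \cite{BW} conjectured that the linearization at this flow damps the non-shear modes at the rate $\sqrt\nu$. Lin and Xu \cite{LX} proved a qualitative version. Wei, Zhang and Zhao \cite{WZZ} proved the conjecture; see \cite{IMM,WZ} for other approaches. For the nonlinear equation, \cite[Theorem 1.6]{WZZ} states that
\begin{equation}\label{ED}
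\|P_{\neq0}\Om(t)\|_{L^2}\le Ce^{-c\sqrt\nu t}\|P_{\neq0}\Om_0\|_{L^2},\qquad 0\le t\le\tau/\nu,
\end{equation}
provided $\|P_2\Om_0\|_{L^2}\sim1$ and $\|(I-P_2)\Om_0\|_{L^2}\le\nu^\gamma$ with $\gamma>\frac23$. The optimal $\gamma$ was left open there.

For more regular data, Chen, Jia, Wei and Zhang \cite{CJWZ} proved enhanced dissipation for perturbations of size $\nu^{1/3}$ in $H^3$, with the $H^3$ norm on the right-hand side. In $L^2$ we know of no improvement on $\frac23$. For the Poiseuille flow, which also has a critical point, Del Zotto \cite{DZ} obtained the exponent $\frac23+$ in $L^2$, and N.~Zhang \cite{Z} recently reached $\frac58$ in $H^1_xL^2_y$ for data with a smooth shear part; see also \cite{XC,CEW,LZZ}. For monotone flows, the exponent $\frac12$ in $H^{\log}_xL^2_y$ is due to Masmoudi and Zhao \cite{MZ} and to Li and Zhao \cite{LZ}. Its sharpness for the Couette flow is due to Li, Masmoudi and Zhao \cite{LMZ}.

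Our first result reaches the exponent $\frac12$ for the Kolmogorov flow, with no regularity beyond $L^2$.

\begin{theorem}\label{T1}
There is an absolute constant $N_0$ with the following property. For $\delta\in(0,1)$, $\tau>0$ and $C_1>1$, there are $\nu_0,c,C>0$ such that \eqref{ED} holds whenever $0<\nu<\nu_0$ and
\[
C_1^{-1}\le\|P_2\Om_0\|_{L^2}\le C_1,\qquad \|(I-P_2)\Om_0\|_{L^2}\le\nu^{\frac12}|\log\nu|^{-N_0}.
\]
\end{theorem}

Our second result shows that the exponent cannot be lowered.

\begin{theorem}\label{T2}
For $\delta\in(0,1)$ there are $c,\ep_0>0$ such that, for all $\nu>0$ and $0<\ep\le\ep_0$, one can find a smooth $\Om_0$ with $\|\Om_0-\sin y\|_{L^2}\le\ep$ and a time $0<t_0\le\ep^{4/3}/\nu$ for which
\[
\|P_{\neq0}\Om(t_0)\|_{L^2}\ge ce^{c\ep^2/\nu}\|P_{\neq0}\Om_0\|_{L^2}>0 .
\]
\end{theorem}

\begin{remark}
Thus \cite[Theorem 1.6]{WZZ} is true for every $\gamma>\frac12$. It is false for every $\gamma<\frac12$, even if $C$ is replaced by a power of $1/\nu$. More precisely, \eqref{ED} fails on balls of radius $\ep(\nu)$ as soon as $\ep(\nu)/\sqrt\nu\to\infty$. We do not decide whether the logarithm in Theorem \ref{T1} can be removed.
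\end{remark}

\begin{remark}
The following heuristic explains the difficulty. Near a critical point of the shear, a vortex of radius $r$ and amplitude $r$ is as strong as the ambient strain. Its $L^2$ norm is $r^2$ and its Reynolds number is $r^3/\nu$. So once the perturbation is much larger than $\nu^{2/3}$, the solution need not stay close to the linearized one. Our proof does not compare the two.
\end{remark}

\section{Sketch of the proof}\label{S2}

\subsection{The normalized problem}
It suffices to halve the non-shear part in a time of order $\nu^{-1/2}$. After dividing by the amplitude of the bar state and changing time (see Section \ref{S7}), we have to study
\begin{equation}\label{NS2}
\pa_t\Om+U\cdot\na\Om=\kappa(\Delta+1)\Om,\qquad \kappa(t)=\frac{\nu}{1-\nu t},\qquad 0\le t\le2T_*,\quad T_*=K\nu^{-1/2},
\end{equation}
where
\begin{equation}\label{data}
\Om=\sin y+w,\qquad P_2w(0)=0,\qquad \|w(0)\|\le\ep:=\eta\sqrt\nu,\qquad \eta=|\log\nu|^{-N}.
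\end{equation}
By approximation we may assume that the solution is smooth.

Throughout, $\|\cdot\|$ is the $L^2$ norm, $\ip\cdot\cdot$ is the bilinear pairing, and $M$ is the one-dimensional maximal operator. On a circle, $|x|$ and $|y|$ denote the distance to $0$. We write $A\lsm B$ if $A\le CB$ with $C=C(\delta)$. We write $A\lap B$ if $A\le C(\delta,K)|\log\nu|^{m}B$ with an absolute exponent $m$. We fix $N$ larger than all the exponents $m$ that occur, then $K\ge1$ large, and finally take $\nu$ small. Thus $A\lap\eta B$ implies $A\le o(1)B$ as $\nu\to0$.

As in \cite{BVW}, we subtract the heat evolution of the initial shear. Let
\[
\pa_th=\kappa(\pa_y^2+1)h,\qquad h(0)=P_0w(0),\qquad \om=w-h,
\]
so that $\om(0)=P_{\neq0}w(0)$. Put
\[
u=\cos y,\quad Q=1+\Delta^{-1},\quad g=Qh,\quad \psi=(-\Delta)^{-1}\om,\quad V=(V^1,v)=(\psi_y,-\psi_x).
\]
Let $u_h=\pa_y(-\Delta)^{-1}h$ and $b=u_h+V^1$. Then $U=(u+b,v)$ and
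\begin{equation}\label{om}
\pa_t\om+U\cdot\na\om+(u+h')v=\kappa(\Delta+1)\om .
\end{equation}
For $f\in\{h,g\}$ and $0\le m\le3$, the heat equation gives
\begin{equation}\label{heat}
\|\pa_y^mf\|\lsm\ep(\nu t)^{-\frac m2},\qquad \|\pa_y^mf\|_{L^\infty}\lsm\ep(\nu t)^{-\frac m2-\frac14},\qquad \int_0^{2T_*}\|f'\|^2dt\lsm\eta^2 .
\end{equation}
We measure $\om$ by
\[
\sigma^2=\sup_{t\le2T_*}\|\om\|^2+\nu\int_0^{2T_*}\|\na\om\|^2dt .
\]

We use the difference of enstrophy and energy, as in \cite{LX,WZZ}. Since $\delta<1$, functions of mean zero satisfy $\ip{Qf}f\sim\|(I-P_2)f\|^2$ and $\|\na Qf\|\sim\|\na(I-P_2)f\|$. From \eqref{NS2},
\begin{equation}\label{arnold}
\frac12\frac d{dt}\ip{Qw}w+\kappa\|\na Qw\|^2=0,\qquad \|\pa_tP_2w\|=\|P_2\pa_y(vw)\|\lsm\|P_{\neq0}w\|^2 .
\end{equation}
As $P_2w=P_2\om$ and $T_*\ep=K\eta$, it follows that
\begin{equation}\label{apriori}
\sigma+\sup_t\|w\|+\nu^{\frac12}\|\na w\|_{L^2_tL^2}\lsm\ep,\qquad \sup_t\|P_2\om\|\lap\eta\sigma .
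\end{equation}
Splitting frequencies at $1/\nu$ gives $\|f\|_{L^\infty}\lap\|f\|_{H^1}+\nu\|f\|_{H^2}$. Hence
\begin{equation}\label{sup}
\|V\|_{L^\infty}\lap\sigma+\nu\|\na\om\|,\qquad \|b\|_{L^\infty}\lap\ep+\nu\|\na\om\| .
\end{equation}
Finally, testing \eqref{om} with $Q\om=\om-\psi$ and using $g'=h'-u_h$, we get
\begin{equation}\label{energy}
\frac12\frac d{dt}\ip{Q\om}\om+\kappa\|\na Q\om\|^2=-\int g'v\om\,dxdy .
\end{equation}

\subsection{The two main estimates}
Theorem \ref{T1} follows from two propositions on \eqref{NS2}--\eqref{data}. The first one bounds the energy that the shear can transfer to $\om$.

\begin{proposition}\label{P1}
For $t\le2T_*$, we have $\big|\int_0^t\!\int g'v\om\big|\lap\eta\sigma^2$.
\end{proposition}

\begin{proposition}\label{P2}
There is $t\in[T_*,2T_*]$ such that $\|P_{\neq0}\om(t)\|\lsm K^{-1/8}\sigma$.
\end{proposition}

Away from the critical points $y=0,\pi$, a positive commutator controls $v$ (Section \ref{S4}). Near them we use instead that $\sin y$ is monotone, so that the vorticity can serve as a vertical coordinate. In that coordinate there is no vertical transport. Section \ref{S5} implements this idea through a renormalized vorticity $\zeta$, which makes sense even if the level lines of $\Om$ overturn. The construction is inspired by the finite-amplitude wave activity of \cite{KM} and by the renormalization of \cite{DL}. Together with a resolvent bound (Section \ref{S3}), it gives Proposition \ref{P2}.

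The same idea proves Proposition \ref{P1} for $t\ge\nu^{-1/3}$, when $h'$ is small. At earlier times $\sin y+h$ may be far from monotone. We then use $\zeta$ and the Rayleigh equation to construct curves which almost move with the fluid, and we compute the transfer in strips around these curves (Section \ref{S6}). Theorem \ref{T2} is proved in Section \ref{S8}.

\section{The Rayleigh equation}\label{S3}

\subsection{A uniform pointwise bound}
Let $\Sigma=\{\theta:|\mathrm{Re}\,\theta|\le\frac\pi2,\ 0<\mathrm{Im}\,\theta\le2\}$. For real $k\ge1/\delta$ and $\theta\in\Sigma$, put $z=\cos\theta$ and
\[
H=-\pa_y^2+k^2-\frac u{u-z},\qquad D(y)=|y|+|\theta|,\qquad \cK(y)=\sum_\pm\frac1{|y\pm\mathrm{Re}\,\theta|+\mathrm{Im}\,\theta}.
\]
The product formula for $\cos y-\cos\theta$ gives $\cK\sim D/|u-z|$. The next lemma is a pointwise form of the limiting absorption principle. The blow-up method follows \cite{WZZ1}.

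\begin{lemma}\label{LAP}
The operator $H:W^{2,1}(\T)\to L^1(\T)$ is invertible, and $|\phi(y)|\lsm D(y)\|H\phi\|_{L^1}$ uniformly in $k$ and $\theta$.
\end{lemma}

\begin{proof}
As $H$ is Fredholm of index zero, it suffices to prove the bound. If it fails, there are $k_n$, $\theta_n$, $\psi_n$ and $y_n\in[-\pi,\pi]$ such that $|\psi_n|\le D_n$, with equality at $y_n$, and $\|H_n\psi_n\|_{L^1}\to0$.

\smallskip
{\bf Step 1.} Compactness. Let $r_n=D_n(y_n)$, $a_n=r_nk_n$, and
\[
\phi_n(Y)=r_n^{-1}\psi_n(r_nY),\qquad q_n(Y)=r_n^{-2}(\cos r_nY-\cos\theta_n).
\]
Then $-\phi_n''+(a_n^2+q_n''/q_n)\phi_n\to0$ in $L^1_{loc}(\mathbb R)$. Along a subsequence, $r_n\to r$, $\theta_n/r_n\to Z$ and $y_n/r_n\to Y_*$, with $|Y_*|+|Z|=1$, and $\mathrm{Im}\,q_n$ has a fixed sign. Moreover $q_n\to q$ in $C^\infty_{loc}$, where
\[
q=r^{-2}(\cos rY-\cos rZ)\ \text{ if }r>0,\qquad q=\tfrac12(Z^2-Y^2)\ \text{ if }r=0.
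\]
Let $\mathcal O$ be $\mathbb R$ with the double zeros of $q$ removed. These occur only if $Z=0$, and $Y_*\in\mathcal O$.

Near a simple zero of $q$ we have $q_n''/q_n=(q_n''/q_n')(\log q_n)'$. Hence $q_n''/q_n=B_n'$, where $B_n$ converges in $L^2_{loc}(\mathcal O)$. Test the equation with $\chi^2\bar\phi_n$, $\chi\in C_c^\infty(\mathcal O)$, and integrate $B_n'$ by parts. Since $\phi_n$ is locally bounded, we obtain $\int\chi^2(|\phi_n'|^2+a_n^2|\phi_n|^2)\le C_\chi$. So a subsequence converges weakly in $H^1_{loc}(\mathcal O)$, and locally uniformly, to some $\phi$ with $|\phi(Y_*)|=1$. The same bound then shows that $a_n$ is bounded, say $a_n\to a$. We arrive at
\begin{equation}\label{lim}
-\phi''+(a^2+q''/q)\phi=0\ \text{ in }\mathcal O,\qquad |\phi|\le|Y|+|Z|,
\end{equation}
where $1/q$ means $1/(q\pm i0)$ at simple zeros.

\smallskip
{\bf Step 2.} We show that $\phi=0$, which is a contradiction. If $r>0$, we undo the scaling and assume $r=1$. Then $\phi$ is periodic, $a>1$, and $q''/q=-1-z/(u-z)$ with $z=\cos Z$. If $r=0$, then $q''/q=2/(Y^2-Z^2)$. At infinity the solutions then behave like $e^{\pm aY}$ if $a>0$, and like $Y^2$ or $Y^{-1}$ if $a=0$. So \eqref{lim} forces $\phi=O(|Y|^{-1})$ and $\phi'=O(Y^{-2})$.

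Suppose $Z\in i[0,\infty)$. Then $a^2+q''/q>0$, and $\phi$ vanishes on $\pa\mathcal O$. The maximum principle gives $\phi=0$.

Suppose $Z$ is neither real nor imaginary, and test \eqref{lim} with $\bar\phi$. For $r=0$ the imaginary part gives $\phi=0$. For $r=1$ we get
\[
\int|\phi'|^2+(a^2-1)|\phi|^2=z\int\frac{u|\phi|^2}{|u-z|^2}-|z|^2\int\frac{|\phi|^2}{|u-z|^2}.
\]
As $z\notin\mathbb R$, the first integral on the right vanishes. Hence $\phi=0$.

Suppose $Z\neq0$ is real. If $r=1$ and $z=0$, then $q''/q=-1$ and $\phi=0$. Otherwise $q''(Z)=q''(-Z)\neq0$, and the imaginary part of the tested equation gives $\phi(\pm Z)=0$. By Hardy's inequality, $\phi\in H^2_{loc}$. The real part can now be written as $\int|\phi'-q'\phi/q|^2+a^2|\phi|^2=0$. So $a\phi=0$ and, since $\phi\in C^1$, $\phi$ is a constant multiple of $q$. This gives $\phi=0$, by $a>1$ if $r=1$ and by decay if $r=0$.
\end{proof}

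From now on $\rho\in[\nu^{1/3},\frac1{100}]$ is a length scale and $d(y)=|\sin y|+\rho$.

\subsection{A Poincar\'e inequality for the linearized Euler equation}

\begin{lemma}\label{Poin}
Let $P_0f=0$ and $\pa_tf+u\pa_xQf=\rho d\,\pa_xG$ on $\mathbb R\times\T^2_\delta$. If $f=f_1+f_2$, then, with norms in $L^2(\mathbb R\times\T^2_\delta)$,
\[
\|f\|\lsm\|G\|+\|f_1\|+\|f_2\|^{3/4}\big(\rho\|f_2\|+\rho\|\pa_yf_2\|\big)^{1/4}.
\]
\end{lemma}

\begin{proof}
By Plancherel's theorem and H\"older's inequality, it suffices to prove this in $L^2(\T)$ for
\[
(u-c)f-u\phi=\rho dG,\qquad \phi=(k^2-\pa_y^2)^{-1}f,\qquad c\in\mathbb R,\quad k\ge1/\delta .
\]
The case $|c|\ge2$ is immediate, because $\|u(f-\phi)\|\le\|f\|$. Shifting $y$ by $\pi$ if necessary, assume $0\le c\le2$. Write $c=\cos\theta_0$ with $\theta_0\in[0,\frac\pi2]\cup i[0,\frac32]$, and take $\theta=\theta_0+i\rho$. Then $|z-c|+\rho d\lsm\rho D$, and
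\[
H\phi=R:=\frac{\rho dG+(c-z)f}{u-z},\qquad |R|\lsm\rho\cK(|G|+|f|).
\]
Lemma \ref{LAP} gives $|f|=|R+u\phi/(u-z)|\lsm|R|+\cK\|R\|_{L^1}$. Since $\|\cK\|_{L^p}\lsm\rho^{1/p-1}$ for $\frac43\le p\le\infty$,
\[
\|f\|\lsm\|R\|+\rho^{-1/2}\|R\|_{L^1}\lsm\|G\|+\|f_1\|+\rho^{1/4}\|f_2\|_{L^4}.
\]
The Gagliardo--Nirenberg inequality finishes the proof.
\end{proof}

\subsection{Test functions attached to streamlines}
Let $y_j=j\rho$ for the integers $j$ with $|y_j|\le1$, and let $I_j=[y_j-\rho,y_j+\rho]$. Fix $0\le\chi\in C_c^\infty(-1,1)$ whose integer translates sum to $1$. Set
\[
\chi_j(y)=\chi\big((y-y_j)/\rho\big),\qquad \bar f_j(x)=\rho^{-1}\int f(x,y)\chi_j(y)\,dy .
\]
Let $c_j=\cos y_j$, and let $z_j,H_j,D_j,\cK_j$ correspond to $\theta_j=y_j+i\rho$. Fix an even $\Upsilon\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. We define
\[
\varphi_j(x,y)=\frac1{2\pi\delta}\sum_{k\in\delta^{-1}\mathbb Z\setminus\{0\}}\Upsilon(\rho k)e^{ikx}\frac{G_{k}(y)}{u(y)-z_j},\qquad G_k=H_j^{-1}(\rho^{-1}\chi_j).
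\]

\begin{lemma}\label{kernel}
Let $\Phi_j=(u-c_j)\pa_x\varphi_j$. Then
\begin{equation}\label{kb}
\sum_{|\alpha|\le2}\rho^{|\alpha|}|\pa^\alpha\varphi_j|+(|x|+D_j)|\pa_x\varphi_j|+|\pa_y\Phi_j|\lap\sK_j(x,y):=\frac{\cK_j(y)}{|x|+\rho}.
\end{equation}
Moreover, for $\varphi=\varphi_j(\cdot-x_0,\cdot)$,
\begin{equation}\label{kid}
\ip\om{(u-z_j)\varphi_x}-\ip{uv}\varphi=\Upsilon(-i\rho\pa_x)\bar v_j(x_0).
\end{equation}
\end{lemma}

\begin{proof}
The left side of \eqref{kid} is $\ip v{-\Delta((u-z_j)\varphi)-u\varphi}$, so the identity follows from the definition of $G_k$.

To prove \eqref{kb}, drop the index $j$ and let $1/\delta\le k\le2/\rho$. Suppose that $|H\phi|\lap\cK$. As $\|\cK\|_{L^1}\lap1$, Lemma \ref{LAP} gives $|\phi|\lap D$, hence $|(k^2-\pa_y^2)\phi|\lap\cK$. The Green function $\Gamma$ of $k^2-\pa_y^2$ satisfies $k|\Gamma|+|\Gamma'|\lsm e^{-k|y|}$. Also $ke^{-k|y|}\lsm(|y|+\rho)^{-1}$ and $(|\cdot|+\rho)^{-1}*\cK\lap\cK$. Therefore
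\begin{equation}\label{Gb}
|\phi|\lap D,\qquad k|\phi|+|\phi'|\lap1,\qquad k^2|\phi|+k|\phi'|+|\phi''|\lap\cK .
\end{equation}
This applies to $G_k$. Since $H(k\pa_kG_k)=-2k^2G_k$, it applies in turn to $k\pa_kG_k$ and to $(k\pa_k)^2G_k$. Now use
\[
|u-z|^{-1}\sim\cK/D,\qquad |u'|\le D,\qquad |z-c|\lsm\rho D,\qquad \cK+D^{-1}\lsm\rho^{-1}.
\]
For each of these three functions $\phi$, \eqref{Gb} yields
\[
\sum_{m\le2}\rho^m\Big|\pa_y^m\frac\phi{u-z}\Big|+D\Big|\frac{k\phi}{u-z}\Big|+\Big|\pa_y\Big(\frac{u-c}{u-z}k\phi\Big)\Big|\lap\cK .
\]
It remains to sum over $k$. Let $a(k)$ vanish for $|k|\ge2/\rho$ and satisfy $|(k\pa_k)^ma|\le1$ for $m\le2$. The sequence $a(k)$ and the first differences of $ka(k)$ are bounded, and both have total variation $\lap1$. By Abel summation, $F=\sum_{k\neq0}a(k)e^{ikx}$ obeys $|F|+|x||F'|\lap(|x|+\rho)^{-1}$. This gives \eqref{kb}.
\end{proof}

\section{Inviscid damping away from critical points}\label{S4}

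We use a Morawetz identity in the vertical frequency. Related positive commutators appear in \cite{WZ} and, with a bounded multiplier for the Poiseuille flow, in \cite{Z}.

\begin{lemma}\label{Mor}
We have $\int_0^{2T_*}\|v\sin y\|_{L^\infty}^2dt\lap\sigma^2$.
\end{lemma}

\begin{proof}
Write \eqref{om} as $\pa_t\om+u\pa_xq=F$, where $q=Q\om$ and
\[
F=\kappa(\Delta+1)\om-\mathcal N,\qquad \mathcal N=b\om_x+vw_y=\pa_x(u_h\om)+\mathrm{div}(Vw).
\]
Set $\cD=\|q_x\sin y\|_{H^{-1}}^2+\|q_x\|_{H^{-2}}^2$, so that $\cD\lsm\sigma^2$. From $\om_x=q_x-v$ and $\Delta(v\sin y)=\om_x\sin y+2\pa_y(uv)+v\sin y$, we get
\begin{equation}\label{Dc}
\|v\|+\|\om_x\sin y\|_{H^{-1}}+\|v\sin y\|_{H^1}\lsm\cD^{1/2},\qquad \|v\sin y\|_{L^\infty}\lap\cD^{1/2}+\nu\|\na\om\| .
\end{equation}
It is thus enough to prove $\int\cD\,dt\lap\sigma^2$.

\smallskip
{\bf Step 1.} The commutator. For $k\neq0$, let $q_l$ and $F_l$ be the coefficients of $e^{ikx+ily}$, and let $W_l=(k^2+l^2)^{-1}$. Then
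\[
\dot q_l=(1-W_l)\big(-\tfrac{ik}2(q_{l+1}+q_{l-1})+F_l\big).
\]
Define $\mu_l$ by $\mu_l-\mu_{l-1}=W_l/(1-W_l)$ and $\mu_{-1}=-\mu_0$. Since $|k\mu_l|\lsm1$, the quantity $J=\sum_{k,l}k\mu_l\,\mathrm{Im}(\bar q_lq_{l+1})$ satisfies $|J|\lsm\sigma^2$. Differentiating and shifting indices, we find
\[
\dot J=-\sum_{k,l}\frac{k^2}2\Big(\frac{W_l}2|q_{l+1}-q_{l-1}|^2+e_l|q_l|^2\Big)+\mathrm{Im}\sum_{k,l}\bar F_l\,k(1-W_l)(\mu_lq_{l+1}-\mu_{l-1}q_{l-1}),
\]
where
\[
e_l=e_{-l}=(\mu_l+\tfrac12)(W_l-W_{l+1})+(\mu_{l-1}-\tfrac12)(W_{l-1}-W_l).
\]
For $l\ge1$ we have $\mu_l\ge(l+\frac12)W_l$ and $\mu_{l-1}\ge(l-\frac12)W_l$. Equivalently,
\[
\mu_l+\frac12\ge\frac{W_l}{2W_{l+1}},\qquad \mu_{l-1}-\frac12\ge-\frac{W_l}{2W_{l-1}} .
\]
As $W_l-W_{l+1}=(2l+1)W_lW_{l+1}$, this gives $e_l\ge W_l^2$. Also $e_0\ge(1+W_0)W_0W_1=W_0^2$. So the first term of $\dot J$ is at most $-c\cD$.

\smallskip
{\bf Step 2.} The forcing. Let $a_l=k(1-W_l)\mu_lq_l$. The factor multiplying $\bar F_l$ is
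\[
a_{l+1}-a_{l-1}+O(W_l^{1/2})(|q_{l+1}|+|q_{l-1}|).
\]
Hence the second term of $\dot J$ has the form $\ip F{m_0\sin y+m_1}$, where $\|m_0\|_{H^s}+\|m_1\|_{H^{s+1}}\lsm\|\om\|_{H^s}$ for $s=0,1$. Its viscous part is $O(\nu\|\na\om\|^2)$. By \eqref{sup} and \eqref{Dc},
\begin{align*}
|\ip{\mathcal N}{m_1}|&\lap\ep\sigma(\sigma+\nu\|\na\om\|),\\
|\ip{vw_y}{m_0\sin y}|&\lap\sigma\|\na w\|(\cD^{1/2}+\nu\|\na\om\|),\\
|\ip{b\om_x}{m_0\sin y}|&\lsm\cD^{1/2}\|bm_0\|_{H^1}\lap\cD^{1/2}(\ep+\nu\|\na\om\|)\|\na\om\| .
\end{align*}
In the last line we also used $\|hm_0\|\lsm\ep\|m_0\|_{H^1}$ and $\|\na V\|_{L^4}\|m_0\|_{L^4}\lsm\sigma\|\na\om\|$. We integrate in time, using \eqref{apriori}, $T_*\ep=K\eta$ and $\cD\lsm\sigma^2$. The result is $\int\cD\lap\sigma^2+\eta\sigma(\int\cD)^{1/2}$, which proves the lemma.
\end{proof}

\section{The renormalized vorticity}\label{S5}

We work on $I=[T,2T]$ in one of the two cases
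\[
\text{(a)}\ \ 100\le T\le\nu^{-1/3},\ \ \rho=1/T;\qquad\qquad \text{(b)}\ \ T=T_*,\ \ \rho=\nu^{1/4}.
\]
In both, $\nu\le\rho^3$, $1/T\le\rho$ and $\nu T\le K\rho^2$. So \eqref{heat} gives, on $I$,
\begin{equation}\label{hb}
\ep\le\eta\rho^{\frac32},\qquad \|h\|_{L^\infty}\lsm\eta\rho,\qquad \|h'\|\lsm\eta\rho^{\frac12},\qquad \nu T\|h'\|_{L^\infty}^2\lsm\eta^2\rho^2 .
\end{equation}
With the abbreviation $p=y+su(y)$, we define a measure $\zeta(t)$ by
\[
\ip\zeta\varphi=\int\!\!\int_h^w\varphi(x,p)\,ds\,dxdy .
\]
For a measure $f=f_x(dy)\,dx$, let $\|f\|_1$ be its total variation. Let $[f]$ be the $L^2$ norm of the function $(x,y)\mapsto\rho^{-1}|f_x|([y-\rho,y+\rho])$. We also set $n(x)=\|\na V(x,\cdot)\|_{L^2_y}$, so that $\|n\|_{L^2_x}\lsm\sigma$ and $\|nd^{-1/2}\|\lap\sigma$.

For every $a\in\T$,
\begin{equation}\label{avg}
\Big|\int_h^w\frac{ds}{|p-a|+\rho}\Big|\lap\frac{|\om|}{|y-a|+\rho+\min(|u\om|,1)} .
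\end{equation}
Indeed, $p$ runs over a segment of length $|u\om|$ which starts within $\rho/4$ of $y$. If $|u\om|\le\frac14(|y-a|+\rho)$, the integrand is comparable to $(|y-a|+\rho)^{-1}$. Otherwise we take $p$ as the variable and obtain the bound $C|\log\rho|\,|\om|(1+|u\om|^{-1})$.

\begin{lemma}\label{ren}
There are measures $e,F_0,F_1,f_\alpha$ such that $\zeta=\om-\pa_ye$ and, for all smooth $\varphi$ with $P_0\varphi=0$,
\begin{equation}\label{R}
\frac d{dt}\ip\zeta\varphi=\ip{(u+b)\zeta+F_0+dF_1}{\varphi_x}-\ip{uv}\varphi+\sum_{|\alpha|\le2}\rho^{|\alpha|-1}\ip{f_\alpha}{\pa^\alpha\varphi}.
\end{equation}
For $t\in I$ they satisfy
\[
[\zeta]\lap\sigma,\qquad \|e\|_1+[F_0]\lsm\ep\sigma,\qquad [\pa_xF_0]\lsm\rho\sigma .
\]
Each $f\in\{e,F_1,f_\alpha\}$ splits as $f=f^{(2)}+f^{(1)}$, where
\begin{align*}
&[f^{(2)}]\lap\eta\rho\sigma,\qquad \|f^{(1)}\|_1\lap\sigma^2\qquad\text{for }f\in\{e,F_1\},\ t\in I,\\
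&\int_I[f_\alpha^{(2)}]^2dt\lsm\nu\sigma^2,\qquad \int_I\|f_\alpha^{(1)}\|_1dt\lap\sigma^2 .
\end{align*}
\end{lemma}

\begin{proof}
By \eqref{avg}, $\rho^{-1}|\zeta_x|([a-\rho,a+\rho])\lap\int|\om(x,y)|(|y-a|+\rho)^{-1}dy$. Hence $[\zeta]\lap\sigma$.

Every measure $f$ below is obtained by moving a signed mass of total variation $E(x,y)$ vertically from $(x,y)$, over distances at most $|h|+|\om|$. We call $E$ its density. Suppose $E\lsm E_2+E_1$. Let $f^{(2)}$ be the part that comes from $E_2$ on $\{|\om|\le\rho\}$, which moves by at most $2\rho$. Then
\begin{equation}\label{push}
[f^{(2)}]\lsm[E_2],\qquad \|f^{(1)}\|_1\lsm\|E_1\|_1+\rho^{-1}\|\om E_2\|_1 .
\end{equation}
For example, let $\ip e\phi=\int\!\int_h^wus\int_0^1\phi(x,y+\lambda us)\,d\lambda\,ds\,dxdy$. Then $\zeta=\om-\pa_ye$, and $e$ has density $\lsm|h\om|+\om^2$. This gives the bounds for $e$.

Let $\mathcal G(x,y,w)=\int_0^w\varphi(x,p)\,ds$. Since $P_0\varphi=0$, we have $\ip\zeta\varphi=\int\mathcal G(x,y,w)$. The identity $\mathcal G_w=\varphi(x,y)+u\int_0^w\varphi_y(x,p)\,ds$ leads to
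\[
\mathcal G_y-u\mathcal G_w=-u\varphi(x,y)+\sin y\int_0^w(\sin y-s)\varphi_y(x,p)\,ds .
\]
As $(\pa_t+U\cdot\na)w=-uv+\kappa(\Delta+1)w$, we obtain
\begin{equation}\label{R0}
\frac d{dt}\ip\zeta\varphi+\ip{uv}\varphi=\int U^1\!\int_0^w\!\varphi_x(x,p)\,ds+\int v\sin y\!\int_0^w\!(\sin y-s)\varphi_y(x,p)\,ds+\kappa\!\int\mathcal G_w(\Delta+1)w .
\end{equation}

\smallskip
{\bf Step 1.} The first term of \eqref{R0} equals $\ip{U^1\zeta+F_0+dF_1}{\varphi_x}$, where
\[
\ip{F_0}\phi=\int V^1\!\int_0^h\phi(x,p)\,ds,\qquad \ip{F_1}\phi=\int\!\!\int_h^w\frac{U^1(x,y)-U^1(x,p)}{d(p)}\phi(x,p)\,ds .
\]
The densities of $F_0$ and $\pa_xF_0$ are $|hV^1|$ and $|h\pa_xV^1|$, and these masses move by at most $|h|$. Their bounds follow from $\|V\|_{L^\infty_yL^2_x}\lsm\sigma$ and \eqref{hb}. With $l=\eta\rho+\min(|u\om|,1)$, we have
\[
|U^1(x,y)-U^1(x,p)|\lsm l\,d(p)+l^2+l^{1/2}(\ep+n).
\]
By \eqref{avg} with $a=0,\pi$, the density of $F_1$ is
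\[
\lap|\om|\big(l+(\ep+n)d^{-1/2}\big)\lsm\eta\rho|\om|+\big(\om^2+|\om|nd^{-1/2}\big).
\]
Now apply \eqref{push}.

\smallskip
{\bf Step 2.} The second term of \eqref{R0} goes into $f_{(0,1)}$. We may take $E_2=\|v\sin y\|_{L^\infty}(|h|+|\om|)$ on $\{|\om|\le\rho\}$, $E_2=0$ elsewhere, and $E_1=\|v\sin y\|_{L^\infty}\om^2/\rho$. By Lemma \ref{Mor}, this contributes $\lap\ep^2\sigma^2=\eta^2\nu\sigma^2$ to $\int_I[f_\alpha^{(2)}]^2$. It contributes $\lap T^{1/2}\sigma^3/\rho\lap\sigma^2$ to $\int_I\|f_\alpha^{(1)}\|_1$.

\smallskip
{\bf Step 3.} Let $B[w]=(1+u'w)w_y+u|\na w|^2$. We integrate the viscous term by parts. We then subtract the same expression with $w$ replaced by $h$, which vanishes since $P_0\varphi=0$. The result is
\[
\kappa\int\big\{\om\varphi-\om_x\varphi_x-(B[w]-B[h])\varphi_y\big\}+\kappa\int u\int_h^w\big\{h\varphi_y(x,p)-B[h]\varphi_{yy}(x,p)\big\}ds,
\]
where in the first integral $\varphi$ and its derivatives are evaluated at $(x,y+uw)$. Put
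\[
\varpi=|\na\om|+(1+\rho^{-1}\|h'\|_{L^\infty})|\om| .
\]
By \eqref{hb}, $\nu\int_I\|\varpi\|^2\lsm\sigma^2$. All the resulting $f_\alpha$ have density $\lsm E_2+E_1$, with $E_2=\nu(1+|h'|)\varpi$ and $E_1=\nu\varpi^2$. The Cauchy--Schwarz inequality and $\|h'\|\lsm\rho^{1/2}$ give $[E_2]\lsm\nu\|\varpi\|$. Moreover,
\[
\int_I\rho^{-1}\|\om E_2\|_1dt\lsm\rho^{-1}(\nu T)^{1/2}\sup_I(1+\|h'\|_{L^\infty})\,\sigma^2\lap\sigma^2 .
\]
So \eqref{push} gives the bounds for $f_\alpha$.
\end{proof}

\section{Estimates of the energy transfer}\label{S6}

\subsection{Late times}

\begin{lemma}\label{late}
For any interval $J\subset[\nu^{-1/3},2T_*]$, we have $|\int_J\!\int g'v\om|\lap\eta\sigma^2$.
\end{lemma}

\begin{proof}
Let $\lambda(t)=\ep(\nu t)^{-3/4}=\eta(\nu^{1/3}t)^{-3/4}\le\eta$. By \eqref{heat}, $\Gamma=y+uh$ satisfies $\Gamma_y=1+O(\eta)$. So we can define $\phi(t,\cdot)$ by $\phi(t,\Gamma)=g$. Again by \eqref{heat},
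\[
|\phi_y|+(\nu t)^{\frac12}|\phi_{yy}|+t|\phi_{ty}|+(t/\nu)^{\frac12}|\Gamma_t|\lsm\lambda,\qquad \|\phi_y\|\lsm\|g'\| .
\]
Let $\mathcal C(t,y,r)=\int_0^r\big(\phi(t,\Gamma+us)-g\big)ds$. For all real $r$,
\[
|\mathcal C|+t|\mathcal C_t|\lsm\lambda r^2,\qquad |\mathcal C_r|+(\nu t)^{\frac12}|\mathcal C_{ry}|\lsm\lambda|r|,\qquad |\mathcal C_{rr}|\lsm\lambda .
\]
Since $\mathcal C_r=u\int_0^r\phi_y(t,\Gamma+us)\,ds$, we also have
\[
\mathcal C_y-(u+h')\mathcal C_r=-g'r+\sin y\int_0^r(\sin y-h-s)\phi_y(t,\Gamma+us)\,ds .
\]
The last integral is $O\big(|r|(M\phi_y)(\Gamma)+\lambda r^2\big)$. We differentiate $\int\mathcal C(t,y,\om)$ by means of \eqref{om} and integrate the viscous term by parts. This gives
\[
\Big|\frac d{dt}\int\mathcal C(t,y,\om)+\int g'v\om\Big|\lsm\lambda\Big(\frac{\sigma^2}t+\nu\|\na\om\|^2\Big)+\|v\sin y\|_{L^\infty}\big(\|g'\|\sigma+\lambda\sigma^2\big).
\]
On $J$ we have $\int\lambda\,dt/t\lsm\eta$ and $\sigma\|\lambda\|_{L^2_t}\lsm\eta$. The claim follows from \eqref{heat} and Lemma \ref{Mor}.
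\end{proof}

\subsection{Almost material curves}
In the rest of this section we are in case (a), so $\rho T=1$. For a family $a=(a_j(x))$, let $\|a\|_{\cL^q}^q=\rho\sum_j\|a_j\|_{L^q_x}^q$. For a measure $f$, let $(\sK f)_j(x_0)=\ip{|f|}{\sK_j(\cdot-x_0,\cdot)}$. The function $\cK_j$ changes by a bounded factor on intervals of length $\rho$, and $\int\cK_j\,dy+\rho\sum_j\cK_j\lap1$. So Schur's test gives
\begin{equation}\label{schur}
\|\sK f\|_{\cL^2}\lap[f],\qquad \|\sK f\|_{\cL^1}\lap\|f\|_1 .
\end{equation}
We define the displacement of the $j$-th strip by
\[
\xi_j(t,x_0)=\mathrm{Re}\,\ip\zeta{\varphi_j(\cdot-x_0,\cdot)} .
\]
It has mean zero in $x_0$. For $y\in I_j$, the flux through the curve $x\mapsto(x,y+\xi_j)$ is
\[
r_j(t,x,y)=v(x,y+\xi_j)-\pa_t\xi_j-U^1(x,y+\xi_j)\pa_x\xi_j .
\]
Call a family $R_j(t,x)\ge0$ \emph{admissible} if $R\le R^{(2)}+R^{(1)}$, with $R^{(2)},R^{(1)}\ge0$ and
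\[
\int_I\|R^{(2)}\|_{\cL^2}^2dt\lap\rho\sigma^2,\qquad \int_I\|R^{(1)}\|_{\cL^1}dt\lap\sigma^2/\rho .
\]
This holds in particular if $\|R^{(2)}\|_{\cL^2}\lap\rho\sigma$ and $\|R^{(1)}\|_{\cL^1}\lap\sigma^2$ at each time.

\begin{lemma}\label{curve}
For $t\in I$ we have $\|\xi\|_{\cL^2}+\rho\|\pa_x\xi\|_{\cL^2}\lap\sigma$. The family $\sup_{y\in I_j}|r_j|$ is admissible.
\end{lemma}

\begin{proof}
{\bf Step 1.} The size of $\xi$. Let $X=\sK\zeta$. By \eqref{kb} and \eqref{schur},
\begin{equation}\label{X}
|\xi_j|+|\theta_j||\pa_x\xi_j|\lap X_j,\qquad \|X\|_{\cL^2}\lap\sigma .
\end{equation}
This proves the first claim. We also need a cubic bound. For $|y|\le\frac54$ we have $u\sim1$, and for $|y|\ge\frac54$ we have $\cK_j\lsm1$. So \eqref{avg} and H\"older's inequality give
\[
\int\cK_j\,d|\zeta_x|\lap\int\big((|\om|\cK_j)^{2/3}+|\om|\big)dy\lap n(x)^{2/3}+n(x).
\]
By Young's inequality,
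\begin{equation}\label{X3}
\sup_j\|X_j\|_{L^3_x}\lap\sigma^{2/3}+\rho^{-1/6}\sigma\lsm\sigma^{2/3}.
\end{equation}

\smallskip
{\bf Step 2.} We show that $S_j=|\pa_t\xi_j+(c_j+\bar b_j)\pa_x\xi_j-\bar v_j|$ is admissible. Use \eqref{R} with $\varphi=\varphi_j(\cdot-x_0,\cdot)$, and let $\Phi=(u-c_j)\varphi_x$. We write $\ip\zeta\Phi=\ip\om\Phi+\ip e{\Phi_y}$, and apply Lemma \ref{kernel} with $|z_j-c_j|\lsm\rho D_j$. This gives
\begin{align*}
S_j(x_0)\lap{}&|(1-\Upsilon(-i\rho\pa_x))\bar v_j|+\Big(\rho\,\sK\om+\sK e+\sK F_1+\sK\pa_xF_0+\rho^{-1}\sum_\alpha\sK f_\alpha\Big)_j\\
&+|\ip{(b-\bar b_j(x_0))\zeta}{\varphi_x}| .
\end{align*}
The first term has $\cL^2$ norm $\lsm\rho\sigma$. The second is admissible by Lemma \ref{ren}, \eqref{schur} and $\nu\le\rho^3$. For the third, note that
\[
|b(x,y)-\bar b_j(x_0)|\lsm D_j(y)^{1/2}(\ep+n(x))+|x-x_0|\,M(\pa_x\bar b_j)(x_0).
\]
By \eqref{kb}, the third term is therefore
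\[
\lap\rho X_j+\big(\sK(nd^{-1/2}\zeta)\big)_j+X_j\,M(\pa_x\bar b_j).
\]
This is admissible, since $\|nd^{-1/2}\zeta\|_1\lsm\|nd^{-1/2}\|[\zeta]\lap\sigma^2$ and $\|M(\pa_x\bar b)\|_{\cL^2}\lsm\sigma$.

\smallskip
{\bf Step 3.} We pass to the displaced points. Let $m_j(x)=\inf_{I_j}M(v_y(x,\cdot))$, so that $\|m\|_{\cL^2}\lsm\sigma$. For $y\in I_j$,
\[
|v(x,y+\xi_j)-\bar v_j|\lap(\rho+X_j)m_j,
\]
which is admissible. Next,
\[
|U^1(x,y+\xi_j)-c_j-\bar b_j|\lap(\rho+X_j)(|\theta_j|+X_j)+(\rho+X_j)^{1/2}(\ep+n).
\]
By \eqref{X}, $\rho\le|\theta_j|$ and $\ep\le\rho^{3/2}$, the product of this quantity with $|\pa_x\xi_j|$ is
\[
\lap\rho X_j+X_j^2+|\theta_j|^{-1}(X_j^3+n^2).
\]
This is admissible by \eqref{X3}, because $\rho\sum_j|\theta_j|^{-1}\lap1$.
\end{proof}

\subsection{Early times}

\begin{lemma}\label{early}
In case (a), we have $|\int_J\!\int g'v\om|\lap\eta\sigma^2$ for every interval $J\subset I$.
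\end{lemma}

\begin{proof}
Let $g_j=\chi_jg$ and $\hat g_j=(\pa_t+\kappa\pa_y^2+\kappa)g_j$. By \eqref{heat} and $\nu T\le\rho^2$,
\begin{equation}\label{gj}
\|g_j'\|+\rho^{-1}\|g_j\|+\rho^{-1/2}\|g_j\|_{L^\infty}+T\|\hat g_j'\|\lsm\eta\rho^{1/2}.
\end{equation}
The function $g\big(1-\sum_j\chi_j(y)-\sum_j\chi_j(y-\pi)\big)$ is supported in $\{|\sin y|\ge\frac12\}$, and its derivative has norm $\lsm\eta\rho^{1/2}$. By Lemma \ref{Mor}, it contributes $\lap\eta\sigma^2$. The symmetry $\Om\mapsto-\Om(-x,y+\pi)$ exchanges the two critical points. So it remains to bound the sum over $j$ of the time integrals of
\begin{equation}\label{id1}
\int g_j'v\om=\frac d{dt}\int g_jw-\int\hat g_jw .
\end{equation}

For fixed $j$, write $\xi=\xi_j$ and $\tilde f(x,y)=f(x,y+\xi)$, and let $W_j=\tilde\Om-\sin y$. Take a smooth $\beta$ with $\beta(s)=s$ for $|s|\le\rho$, $\beta(s)=0$ for $|s|\ge2\rho$, and $|\beta^{(m)}|\lsm\rho^{1-m}$ for $m\le2$. Set
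\[
A_j(x)=|\xi_j|+\rho^{-1/2}\|\om(x,\cdot)\|_{L^2(2I_j)},\qquad a_j=\min(|W_j-h|,\rho),
\]
where $2I_j$ is the concentric double of $I_j$. Then $\|A\|_{\cL^2}\lap\sigma$. The profile $\Theta=\sin y+h$ has $\|\Theta'\|_{L^2(2I_j)}\lsm\rho^{1/2}$, and $W_j-h=\tilde\om+\tilde\Theta-\Theta$. Hence $\|W_j-h\|_{L^2_y(I_j)}\lsm\rho^{1/2}A_j$ at those $x$ where $|\xi|\le\rho$. Consequently, for every $x$,
\begin{equation}\label{aj}
\|a_j\|_{L^2_y(I_j)}\lsm\rho^{1/2}\min(A_j,\rho).
\end{equation}

\smallskip
{\bf Step 1.} We replace $w$ by $\beta(W_j)$ in \eqref{id1}. We claim that, for $f\in H^1_0(I_j)$ and each $x$,
\begin{equation}\label{static}
\Big|\int f(\beta(W_j)-w)\,dy-\xi\int f\Theta'dy\Big|\lsm\rho^{1/2}\|f'\|A_j^2 .
\end{equation}
If $|\xi|>\rho$, then $A_j>\rho$. In this case we use $\|f\|\lsm\rho\|f'\|$ and bound $\int f(\beta(W_j)-h)$, $\int f\om$ and $\xi\int f\Theta'$ separately. If $|\xi|\le\rho$, the expression to be bounded is
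\[
\int f(\beta(W_j)-W_j)+\int\big(f(y-\xi)-f(y)\big)\om+\int f(\tilde\Theta-\Theta-\xi\Theta').
\]
For the first integral we use $|\beta(W_j)-W_j|\lsm|W_j-h|^2/\rho$ and $\|f\|_{L^\infty}\lsm\rho^{1/2}\|f'\|$. The second is $\lsm|\xi|\|f'\|\rho^{1/2}A_j$. By Taylor's formula and one integration by parts, the third is $\lsm\xi^2\|f'\|\|\Theta'\|_{L^2(2I_j)}$. This proves \eqref{static}.

Apply \eqref{static} to $g_j$ and $\hat g_j$, and recall that $\int\xi\,dx=0$. By \eqref{gj}, the total cost of the replacement is $\lsm\eta\sup_I\|A\|_{\cL^2}^2\lap\eta\sigma^2$.

\smallskip
{\bf Step 2.} The equation in the moving strip. With $\mathsf D=\pa_x-\xi_x\pa_y$, equation \eqref{NS2} becomes
\[
\pa_tW_j+\tilde U^1\pa_xW_j+r_j\pa_yW_j+ur_j=\kappa(\pa_y^2+1)W_j+\kappa\mathsf D\,\widetilde{\om_x}.
\]
The field $(\tilde U^1,r_j)$ is divergence free. Also $\int r_j\,dx=0$, because $r_j=-\xi_t-\pa_x\tilde\Psi$ with $\Psi=(-\Delta)^{-1}\Om$. Writing $\beta,\beta',\beta''$ for their values at $W_j$, we deduce
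\begin{align*}
\frac d{dt}\int g_j\beta-\int\hat g_j\beta={}&\int r_j\big(g_j'(\beta-h)-ug_j(\beta'-1)\big)\\
&+\kappa\int g_j\big(W_j\beta'-\beta-\beta''|\pa_yW_j|^2\big)-\kappa\int\mathsf D(g_j\beta')\,\widetilde{\om_x}\\
={}&\mathrm I_j+\mathrm{II}_j+\mathrm{III}_j .
\end{align*}
We have $|\beta-h|+\rho|\beta'-1|\lsm a_j$. Let $R^{(2)}+R^{(1)}$ be the majorant of $\sup_{I_j}|r_j|$ given by Lemma \ref{curve}. By \eqref{gj} and \eqref{aj},
\[
\int_I\sum_j|\mathrm I_j|\,dt\lsm\eta\int_I\big(\|R^{(2)}\|_{\cL^2}\|A\|_{\cL^2}+\rho\|R^{(1)}\|_{\cL^1}\big)dt\lap\eta\sigma^2 .
\]

The other two integrands are supported in $E_j=\{y\in I_j,\ |W_j|\le2\rho\}$. The map $(x,y)\mapsto(x,y+\xi_j)$ preserves measure and sends $E_j$ into $\{|\Om-\sin y_j|\le3\rho\}$. These sets have bounded overlap, since $|y_j|\le1$. Thus
\[
\sum_j\int_{E_j}|\widetilde{\na\om}|^2\lsm\|\na\om\|^2 .
\]
The integrand of $\mathrm{II}_j$ vanishes unless $a_j\ge\rho/2$. By \eqref{aj}, these sets have total measure $\lap\sigma^2/\rho^2$. As $|\pa_yW_j|\le|\widetilde{\om_y}|+2+\|h'\|_{L^\infty}$, we get
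\[
\sum_j|\mathrm{II}_j|\lap\eta\nu\big(\|\na\om\|^2+(1+\|h'\|^2_{L^\infty})\sigma^2/\rho^2\big).
\]
Finally, $\mathsf D(g_j\beta')=-\xi_xg_j'\beta'+g_j\beta''(\widetilde{\om_x}+u\xi_x)$. Therefore
\[
\sum_j|\mathrm{III}_j|\lsm\eta\nu\big(\|\na\om\|^2+\|\pa_x\xi\|_{\cL^2}^2\big)\lap\eta\nu\big(\|\na\om\|^2+\sigma^2/\rho^2\big).
\]
By \eqref{hb} and $\nu T\le\rho^2$, both bounds have integral $\lap\eta\sigma^2$ over $I$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
On $[0,100]$ we use $|\int g'v\om|\lsm\|g'\|\|v\|_{L^\infty_yL^2_x}\|\om\|\lsm\|g'\|\sigma^2$ and \eqref{heat}. We cover $[100,\nu^{-1/3}]$ by $O(|\log\nu|)$ dyadic intervals and apply Lemma \ref{early} to each. Lemma \ref{late} handles the remaining times.
\end{proof}

\section{Nonlinear enhanced dissipation}\label{S7}

\subsection{Proof of Proposition \ref{P2}}
We are in case (b), so $\nu=\rho^4$, $\ep=\eta\rho^2$ and $T=K\rho^{-2}$. Write $\|f\|_I=T^{-1/2}\|f\|_{L^2(I;L^2)}$. Then
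\begin{equation}\label{grad}
\rho\|\na\om\|_I\le K^{-1/2}\sigma .
\end{equation}
Fix an even $\varrho\in C_c^\infty(-1,1)$ with $\int\varrho=1$ and $\int y^2\varrho=0$. Let $S$ be convolution with $\rho^{-2}\varrho(x/\rho)\varrho(y/\rho)$, followed by $P_{\neq0}$. For $|\alpha|\le2$,
\begin{equation}\label{S}
\rho^{|\alpha|}\|\pa^\alpha Sf\|\lsm\min\big([f],\,\rho^{-1}\|f\|_1\big).
\end{equation}
Since $\|e\|_1\lsm\eta\rho^2\sigma$, it follows that
\begin{equation}\label{close}
\|S\zeta-P_{\neq0}\om\|\lsm\rho\|\na\om\|+\eta\sigma .
\end{equation}
Equation \eqref{R} gives
\[
(\pa_t+u\pa_xQ)S\zeta=-\pa_x(G_1+\dots+G_5)+F,\qquad F=\sum_\alpha\rho^{|\alpha|-1}(-\pa)^\alpha Sf_\alpha^{(1)},
\]
where
\begin{gather*}
G_1=[S,u]Q\om,\qquad G_2=-[S,u]\pa_ye,\qquad G_3=u\Delta^{-1}\pa_ySe,\\
G_4=S(b\zeta+F_0+dF_1),\qquad G_5=-\pa_x^{-1}\sum_\alpha\rho^{|\alpha|-1}(-\pa)^\alpha Sf_\alpha^{(2)} .
\end{gather*}
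We estimate $\mathsf G_i=\|G_i/(\rho d)\|$. On the support of the kernel of $S$ we have $|u(y')-u(y)|\lsm\rho d(y)$. By the moment conditions, mollification changes $u$ by $O(\rho^4)$. Hence
\[
\mathsf G_1\lsm\rho\|\na\om\|,\qquad \mathsf G_2\lsm\rho^{-2}\|e\|_1\lsm\eta\sigma .
\]
The operator $\pa_y(k^2-\pa_y^2)^{-1}$ maps $L^1$ to $L^\infty$ uniformly in $k$. So
\[
\mathsf G_3\lsm\|(\rho d)^{-1}\|\,\|Se\|_{L^1_yL^2_x}\lsm\rho^{-3/2}\rho^{-1/2}\|e\|_1\lsm\eta\sigma .
\]
By \eqref{S}, \eqref{sup} and Lemma \ref{ren},
\[
\mathsf G_4\lap\eta\sigma+\rho^2\sigma\|\na\om\|,\qquad \mathsf G_5\lsm\rho^{-3}\sum_\alpha[f_\alpha^{(2)}],\qquad \|F\|_{L^1(I;L^2)}\lap\rho^{-2}\sigma^2\lsm\eta\sigma .
\]
Thus $\sum_i\|G_i/(\rho d)\|_I\lsm K^{-1/2}\sigma$ for small $\nu$.

Let $Z$ solve $(\pa_t+u\pa_xQ)Z=F$ with $Z(T)=0$. The linear flow conserves $\ip{Qf}f$, so $\|Z\|\lap\eta\sigma$ on $I$. Take a cutoff $0\le\vartheta(t)\le1$ supported in $I$, equal to $1$ on its middle third, with $|\vartheta'|\lsm1/T$. We apply Lemma \ref{Poin} to $f=\vartheta(S\zeta-Z)$ and $f_2=\vartheta P_{\neq0}\om$. The cutoff adds the term $\vartheta'\pa_x^{-1}(S\zeta-Z)/(\rho d)$ to $G$, and its $\|\cdot\|_I$ norm is $\lsm\sigma/K$. By \eqref{grad} and \eqref{close}, we conclude that
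\[
\|\vartheta P_{\neq0}\om\|_I\lsm K^{-1/2}\sigma+\sigma^{3/4}(K^{-1/2}\sigma)^{1/4}\lsm K^{-1/8}\sigma .
\]
This proves Proposition \ref{P2}.\qed

\subsection{Proof of Theorem \ref{T1}}
Consider first the normalized problem. By \eqref{energy}, \eqref{apriori} and Proposition \ref{P1}, we have $\sigma^2\lsm\|\om(0)\|^2+o(1)\sigma^2$. So $\sigma\le C(\delta)\|\om(0)\|$ for small $\nu$. We now fix $K=K(\delta)$ large in Proposition \ref{P2}. We obtain $t_*\in[T_*,2T_*]$ with
\begin{equation}\label{step}
\sup_{t\le t_*}\|P_{\neq0}\Om(t)\|\le C(\delta)\|P_{\neq0}\Om(0)\|,\qquad \|P_{\neq0}\Om(t_*)\|\le\tfrac12\|P_{\neq0}\Om(0)\| .
\end{equation}

We return to \eqref{NS}, take $N_0=N+1$, and iterate as in \cite[Section 12]{WZZ}. The computation in \eqref{arnold}, applied to \eqref{NS}, gives for $t\le\tau/\nu$
\[
\|(I-P_2)\Om(t)\|\lsm\nu^{1/2}|\log\nu|^{-N_0},\qquad \|P_2\Om(t)-e^{-\nu t}P_2\Om_0\|\lsm\tau|\log\nu|^{-2N_0}.
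\]
Let $t_1\le\tau/\nu$. After a translation in $y$, we have $P_2\Om(t_1)=a\sin y$, where $a>0$ is bounded above and below in terms of $\delta,\tau,C_1$. Define $\Om^\sharp$ by
\[
\Om(t_1+t)=ae^{-\nu t}\Om^\sharp(s),\qquad s=a(1-e^{-\nu t})/\nu .
\]
For small $\nu$, $\Om^\sharp$ satisfies \eqref{NS2}--\eqref{data} with $\nu/a$ in place of $\nu$. By \eqref{step}, $\|P_{\neq0}\Om\|$ is at least halved at a time $t_2$ with $t_2-t_1$ comparable to $\nu^{-1/2}$. On $[t_1,t_2]$ it grows by at most the factor $C(\delta)$. Starting from $t_1=0$ and repeating this step, we obtain \eqref{ED}.\qed

\section{Instability above the threshold}\label{S8}

In this section we prove Theorem \ref{T2}. The idea that a thin shear defect causes transient exponential growth is due to Gill \cite{G} and, in rigorous form near the Couette flow, to \cite{LMZ}. We place Rayleigh's strip of constant vorticity \cite{Ra} at the critical point. This reduces the problem to two ordinary differential equations.

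\smallskip
{\bf Step 1.} The shear flow. Let $\vartheta>0$ be a small absolute constant, to be fixed below. For $k\in\delta^{-1}\mathbb N$ with $\ell:=1/(2k)\le\vartheta$, put
\[
A=\ell/\vartheta,\qquad t_0=\vartheta^2\ell^2/\nu,\qquad h=Ae^{\nu(t+t_0)\pa_y^2}\big(\mathbf 1_{[-\ell,\ell]}-\ell/\pi\big).
\]
Then $\bar\Om=e^{-\nu t}\sin y+h$ is a smooth solution of \eqref{NS}, and $\|h(0)\|\lsm\ell^{3/2}/\vartheta$. We have $h'=A(\Gamma_--\Gamma_+)$, where $\Gamma_\pm$ is the periodic heat kernel at time $\nu(t+t_0)$ centered at $\pm\ell$. For $t\le t_0$, its width is $O(\vartheta\ell)$.

Let $\bar u$ be the horizontal velocity of $\bar\Om$ minus the constant $e^{-\nu t}$. The velocity of the unsmoothed strip is $A$-Lipschitz and equals $\mp A\ell(1-\ell/\pi)$ at $\pm\ell$. Also $|\cos y-1|\le y^2$ and $\ell^2=\vartheta A\ell$. Hence
\begin{equation}\label{vel}
\int|\bar u\pm A\ell|\,\Gamma_\pm dy\le C\vartheta A\ell,\qquad t\le t_0 .
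\end{equation}

\smallskip
{\bf Step 2.} The linearized equation. Consider the mode $e^{ikx}$. We remove a phase and the factor $e^{-\nu k^2t}$, which lies in $[e^{-1},1]$ for $t\le t_0$. The linearization at $\bar\Om$ becomes
\[
Lf:=\pa_tf+ik\bar uf-\nu f''=ik\phi\,\big(A\Gamma_--A\Gamma_++e^{-\nu t}\cos y\big),\qquad \phi=(k^2-\pa_y^2)^{-1}f .
\]
Take $f(0)=\Gamma_+(0)+i\Gamma_-(0)$. We split $f=f_++f_-+f_0$, where $Lf_\pm=\mp ikA\phi\Gamma_\pm$, $f_+(0)=\Gamma_+(0)$ and $f_-(0)=i\Gamma_-(0)$. Let
\[
a_\pm=\int f_\pm dy,\qquad m(t)=1+kA\int_0^t\|\phi\|_{L^\infty}ds .
\]
Kato's inequality and the maximum principle give $|f_\pm|\le m\Gamma_\pm$ and $|f_0|\le m/A$. The Green function of $k^2-\pa_y^2$ is $\cosh(k(\pi-|y|))/(2k\sinh k\pi)$, which is $\frac12$-Lipschitz. Since $kA=1/(2\vartheta)$, it follows that
\begin{equation}\label{phi}
2k\phi(y)=a_+e^{-k|y-\ell|}+a_-e^{-k|y+\ell|}+O(\vartheta m).
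\end{equation}
We integrate the equation for $f_\pm$ and use \eqref{vel} and \eqref{phi}. With $\lambda=A/(2e)$,
\[
\dot a_\pm=\pm\tfrac{iA}2a_\pm\mp\tfrac{iA}2(a_\pm+e^{-1}a_\mp)+O(\vartheta Am)=\mp i\lambda a_\mp+O(\vartheta\lambda m).
\]
Set $B_\pm=a_+\mp ia_-$. For an absolute constant $C_0\ge1$,
\[
|\dot B_\pm\mp\lambda B_\pm|\le C_0\vartheta\lambda m,\qquad \dot m\le C_0\lambda\big(\max(|B_+|,|B_-|)+\vartheta m\big).
\]
Initially $B_+=2$, $B_-=0$ and $m=1$. Let $\vartheta\le1/(16C_0^2)$, and consider the region
\[
|B_-|\le|B_+|,\qquad m\le8C_0|B_+| .
\]
There $\frac d{dt}|B_+|\ge\frac\lambda2|B_+|$ and $\dot m\le2C_0\lambda|B_+|$, and $|B_-|$ decreases whenever it equals $|B_+|$. So the solution stays in this region, and $|B_+(t_0)|\ge2e^{\lambda t_0/2}$.

If $\vartheta$ is small enough, \eqref{phi} at $y=\pm\ell$ gives $|B_+|\le Ck\|\phi\|_{L^\infty}\le Ck^{-1/2}\|f\|$. Fix such a $\vartheta$. As $\|f(0)\|\le C(\vartheta\ell)^{-1/2}$ and $\lambda t_0=\vartheta\ell^3/(2e\nu)$, we conclude that
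\[
\|f(t_0)\|\ge ce^{c\ell^3/\nu}\|f(0)\| .
\]

\smallskip
{\bf Step 3.} The nonlinear equation. For small $\ep$, choose $k$ so that $\ell^3\sim\ep^2$, $\ell\le\ep^{2/3}$ and $\|h(0)\|\le\ep/2$. Then $t_0\le\ep^{4/3}/\nu$. Take
\[
\Om_0=\bar\Om(0)+s\,\mathrm{Re}\big(e^{ikx}f(0)\big).
\]
For fixed $\nu>0$, the solution at time $t_0$ is differentiable in $s$ with values in $L^2$, and its derivative at $s=0$ solves the linearized equation. Since $P_{\neq0}\bar\Om=0$, Theorem \ref{T2} follows by taking $s>0$ small enough.\qed

\end{document}
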